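# A geometric definition of special unipotent classes

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Throughout, $G$ is a connected reductive group over $\mathbb C$, with Lie algebra $\mathfrak g$, Weyl group $W$ and variety of Borel subgroups $\mathcal B$. We identify unipotent classes with nilpotent orbits by the exponential map, and $\mathfrak g$ with $\mathfrak g^*$ by a nondegenerate invariant symmetric form $\langle\,,\rangle$.

Unipotent classes are tied to $W$ in two ways. The first is given by Lusztig's maps $\Phi,\Psi$ [L4], [L5], whose definition needs little more than the Bruhat decomposition. The second is the Springer correspondence $\mathcal O\mapsto E_{\mathcal O}$, which we normalize so that $E_{\{0\}}=\mathrm{sgn}$. It singles out the *special* classes, those for which $E_{\mathcal O}$ is special in the sense of [L1]; this is a condition on generic degrees. Lusztig has stressed that this definition is not geometric, and in [L3] he began a search for the geometry behind it. We show that special classes can be defined by the dimensions of certain intersections.

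Let $P$ be a parabolic subgroup with Levi subgroup $M$, and let $\mathfrak u$ be the Lie algebra of its unipotent radical. Let $\mathcal O,\mathcal O_M$ be nilpotent orbits of $G,M$. By [L2, 1.2], for $y\in\mathcal O_M$ we have

(a) $\dim\big(\mathcal O\cap(y+\mathfrak u)\big)\le\frac12(\dim\mathcal O-\dim\mathcal O_M)$.

Hence $\mathcal O\cap(\mathcal O_M+\mathfrak u)$ has dimension at most $\frac12(\dim\mathcal O+\dim\mathcal O_M)$. We call this intersection *full* if each of its irreducible components attains the bound. An empty intersection is full.

**Theorem 0.2.** (a) *A nilpotent orbit $\mathcal O$ is special if and only if $\mathcal O\cap(\mathcal O_M+\mathfrak u)$ is full for every parabolic subgroup $P\ne G$ and every special orbit $\mathcal O_M$ of $M$.*

(b) *Assume that no simple factor of $\mathcal O$ is the orbit $A_7$ in type $E_8$. Then $\mathcal O$ is special if and only if, for every parabolic subgroup $P$, all irreducible components of $\mathcal O\cap\mathfrak u$ have dimension $\frac12\dim\mathcal O$.*

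Since $M$ has smaller semisimple rank than $G$, part (a) is an inductive definition of special classes in which no representation appears. I do not know whether the orbit $A_7$ is a true exception to (b).

The "only if" statements come from the following result, which applies to all subgroups and is proved without case analysis. We write $\mathrm{AV}(N)\subset\mathfrak g$ for the associated variety of a finitely generated module $N$ over the enveloping algebra $\mathbf U$ of $\mathfrak g$.

**Theorem 0.3.** *Let $\mathcal O$ be special. Let $H$ be any closed subgroup of $G$, with Lie algebra $\mathfrak h$.*

(a) *There is a finitely generated $(\mathfrak g,H)$-module $N$ such that $\mathrm{AV}(\mathbf U/\mathrm{Ann}\,N)\subset\overline{\mathcal O}$ and $\mathrm{AV}(N)\cap\mathcal O=\mathcal O\cap\mathfrak h^\perp$.*

(b) *The subvariety $\mathcal O\cap\mathfrak h^\perp$ of $\mathcal O$ is coisotropic. In particular its irreducible components have dimension at least $\frac12\dim\mathcal O$.*

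(c) *If $H$ is spherical, then $\mathcal O\cap\mathfrak h^\perp$ is Lagrangian.*

**Corollary 0.4.** *Let $\mathcal O$ and $\mathcal O_M$ be special.*

(a) *For $e\in\mathcal O$, every irreducible component of the Spaltenstein variety $\{gP\in G/P;\ \mathrm{Ad}(g^{-1})e\in\mathfrak u\}$ has dimension $\dim G/P-\frac12\dim\mathcal O$.*

(b) *The number of irreducible components of $\mathcal O\cap(\mathcal O_M+\mathfrak u)$ is the multiplicity of $E_{\mathcal O_M}$ in the restriction of $E_{\mathcal O}$ to the Weyl group of $M$. In particular the intersection is nonempty if and only if this multiplicity is nonzero.*

**0.5.** Special orbits have been characterized before as the image of Spaltenstein's duality [Sp, III], through primitive ideals [BV], and by an integrality condition on a Chevalley basis [Ge], [DY]. The geometry of the special pieces is described in [KP], [FJLS], [JLSY].

The conclusion of 0.4(a) was proved by Spaltenstein when $P$ is a Borel subgroup or $G=GL_n$. He also found that it fails for the class $(3,2,2,1)$ of $SO_8$ [Sp, II.11.6]. Y. Li [Li] proved it for classical groups when all Jordan blocks have sizes of the same parity; see [WW] for further classical cases. For $GL_n$, the last assertion of 0.4(b) is the theorem of Green and Klein on the nonvanishing of Hall polynomials [Kl].

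The conclusion of 0.3(b) was known for symmetric $H$ [KR] and for solvable $H$ [CG, 1.5.7]. For Richardson orbits it is immediate from conormal bundles. It fails in general: if $\mathcal O$ is the minimal orbit of $Sp_4$ and $H$ is the stabilizer of a line, then $\dim\mathcal O=4$ and $\dim(\mathcal O\cap\mathfrak h^\perp)=1$. Results in the direction opposite to 0.3(a) are proved in [GS].

Theorem 0.3 is obtained by bounding from both sides the singular support of the direct image of a character sheaf under $G\to G/H$. The upper bound (Section 1) follows known lines; compare [HK], [MV], [DF]. The lower bound (Section 2) is the new point. In Section 3 we deduce 0.4 and one half of 0.2. The other half is checked in Section 4 for types $B,C,D$ and in Section 5 for exceptional groups, where we use [FJLS] and [JLSY].

## 1. An upper bound for a singular support

**1.1.** Sheaves and cohomology have coefficients in $\mathbb C$, and functors are derived. We write $SS$ for singular support. Let
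$$\tilde G=\{(g,B)\in G\times\mathcal B;\ g\in B\},\qquad \tilde{\mathfrak g}=\{(y,B)\in\mathfrak g\times\mathcal B;\ y\in\mathfrak b\},$$
where $\mathfrak b=\mathrm{Lie}\,B$. Let $K$ and $K'$ be the direct images of the constant sheaves under $\tilde G\to G$ and $\tilde{\mathfrak g}\to\mathfrak g$. These maps are small, and they are Galois coverings with group $W$ over the regular semisimple loci. Hence $W$ acts on $K$ and on $K'$.

Fix a nilpotent orbit $\mathcal O$. Put $E=E_{\mathcal O}\otimes\mathrm{sgn}$ and $K_E=\mathrm{Hom}_W(E,K)$. Let $\mathbf S$ be the direct image of the dualizing complex under the Springer map $T^*\mathcal B\to\mathfrak g$, and let $\mathcal B_x$ be the fibre of this map at $x$. We use the following form of the Springer correspondence [HK], [Br].

(a) *Up to shift, the Fourier transform $\hat K'$ is isomorphic to $\mathbf S$, and its $E$-isotypic part is $E\otimes IC(\overline{\mathcal O})$. For $x\in\mathcal O$, the $E$-isotypic part of the top homology of $\mathcal B_x$ is the space of invariants of the centralizer of $x$.*

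Fix a closed subgroup $H$. Let $\pi:G\to X=G/H$ be the projection and let $o=\pi(1)$, so that $T^*_oX=\mathfrak h^\perp$. We put
$$F=\pi_*K_E.$$

**1.2.** In the rest of this section $\mathcal O$ is special. Fix a maximal torus $T$ in a Borel subgroup $B_0$. Let $T^{rs}$ be the set of elements of $T$ on which no root takes the value $1$, and let $\Delta$ be the Weyl denominator, viewed as a function on $\mathrm{Lie}\,T$. The following result of Joseph, King, Barbasch and Vogan ([Jo], [Ki], [BV]) is the only property of special orbits needed for Theorem 0.3.

(a) *There is a simple highest weight module $L$, with the infinitesimal character of the trivial module, which has the following two properties. First, $\mathrm{AV}(\mathbf U/\mathrm{Ann}\,L)=\overline{\mathcal O}$. Second, if $\Theta\in\mathbb C[T^{rs}]$ is the character of $L$, then the lowest homogeneous term of the Taylor series of $\Delta\Theta$ at $0$ generates the $W$-module $E_{\mathcal O}$.*

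Since $\Delta$ is anti-invariant, the $W$-module generated by $\Theta$ has $E$ as a quotient. Thus the $E$-isotypic component of $\Theta$ is nonzero.

**1.3.** Let $D$ be the ring of differential operators on $G$. Let $\lambda,\rho:\mathbf U\to D$ be the homomorphisms defined by left and by right translations. The regular semisimple part $\tilde G^{rs}=G/T\times T^{rs}$ of $\tilde G$ is étale over $G$, so $D$ acts on $\mathbb C[\tilde G^{rs}]$. Let $\theta\in\mathbb C[\tilde G^{rs}]$ be the inverse image of $\Theta$; it is invariant under conjugation. We show:

(a) *$\rho(u)\theta=0$ for all $u\in\mathrm{Ann}\,L$.*

Embed $T^{rs}$ in $\tilde G^{rs}$ by $t\mapsto(t,B_0)$. Embed $\mathbb C[T^{rs}]$ in the usual ring of formal characters by expanding in the negative roots. Define two linear maps from $\mathbf U$ to this ring by
$$\ell(u)=(\rho(u)\theta)|_{T^{rs}},\qquad \ell'(u)=\sum_\nu\mathrm{tr}(u,L_\nu)\,e^\nu .$$
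Here $\mathrm{tr}(u,L_\nu)$ is the trace of the diagonal block of $u$ on the weight space $L_\nu$. The two maps agree on the enveloping algebra of $\mathrm{Lie}\,T$.

Let $x$ be a root vector of weight $\alpha$ and let $v\in\mathbf U$. The invariance of $\theta$ gives $\ell(xv)=e^\alpha\ell(vx)$, that is,
$$(1-e^{-\alpha})\,\ell(xv)=\ell([x,v]).$$
The same identity holds for $\ell'$, because $\mathrm{tr}(xv,L_\nu)=\mathrm{tr}(vx,L_{\nu-\alpha})$. Induction on the Poincaré–Birkhoff–Witt filtration now gives $\ell=\ell'$.

Hence $\rho(u)\theta$ vanishes on $T^{rs}$ for $u\in\mathrm{Ann}\,L$. As $\mathrm{Ann}\,L$ is stable under $\mathrm{Ad}(G)$, the function $\rho(u)\theta$ vanishes on all conjugates of $T^{rs}$. These cover $\tilde G^{rs}$, and (a) follows.

**1.4.** Let $\mathcal J$ be the set of two-sided ideals $I\subset\mathbf U$ with $\mathrm{AV}(\mathbf U/I)\subset\overline{\mathcal O}$. It is stable under finite intersections and under the antipode $u\mapsto u^\vee$. We recall a standard fact.

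(a) *If a $\mathfrak g$-module is killed by an ideal in $\mathcal J$, then so is its tensor product with a finite dimensional module $Q$.*

It is enough to consider $Q\otimes\mathbf U/I$ with $I\in\mathcal J$. As a left module it has the same associated variety as $\mathbf U/I$. As a right module it has $k=\dim Q$ generators. So the quotient of $\mathbf U$ by its left annihilator embeds in $(Q\otimes\mathbf U/I)^k$, which proves (a).

At a point $g$, the operators $\rho(u)$ and $\lambda(\mathrm{Ad}(g)u^\vee)$ coincide. Hence $D\rho(I)=D\lambda(I^\vee)$ for any two-sided ideal $I$. We call a $D$-module *bounded* if each of its elements is killed by $\rho(I)$ for some $I\in\mathcal J$; replacing $\rho$ by $\lambda$ gives the same notion. Subquotients of bounded modules are bounded.

Let $\mathcal M_E$ be the simple regular holonomic $D$-module corresponding to $K_E[\dim G]$.

(b) *$\mathcal M_E$ is bounded.*

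As a $\mathfrak g$-module under $\rho$, the module $D\theta$ is a quotient of $\mathbb C[G]\otimes\rho(\mathbf U)\theta$, and $\mathbb C[G]$ is a union of finite dimensional modules. So $D\theta$ is bounded, by (a) and 1.3(a).

The $E$-isotypic part of $\mathbb C[\tilde G^{rs}]$ is $E\otimes\mathcal L_E$, where $\mathcal L_E$ is the direct image of an irreducible connection on the regular semisimple locus of $G$. Every nonzero submodule of $\mathcal L_E$ contains the minimal extension $\mathcal M_E$. By 1.2 there is a nonzero homomorphism $D\theta\to\mathcal L_E$. Thus $\mathcal M_E$ is a subquotient of $D\theta$, and (b) follows.

**1.5.** We can now bound $SS(F)$.

(a) *There is a finitely generated $(\mathfrak g,H)$-module $N$, killed by an ideal in $\mathcal J$, such that*
$$SS(F)\cap T^*_oX\ \subset\ \mathrm{AV}(N)\ \subset\ \overline{\mathcal O}\cap\mathfrak h^\perp .$$

Let $m:G\times H\to G$ be the multiplication. By smooth base change, $\pi^*F=pr_{1*}m^*K_E$. Up to shift, this corresponds to the relative de Rham complex of $m^*\mathcal M_E$ along the affine variety $H$. Its terms are $\Omega^j(H)\otimes_{\mathbb C}\mathcal M_E$. Left translation on $G$ commutes with $m$ and fixes the functions on $H$, so $\lambda(\mathbf U)$ acts on these terms through the factor $\mathcal M_E$ only. By 1.4(b), the direct sum $\mathcal N$ of the cohomology modules of the complex is bounded.

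The module $\mathcal N$ is holonomic, with characteristic variety $SS(\pi^*F)$. It is the inverse image of a module on $X$, so $\rho$ and right translations make it a $(\mathfrak g,H)$-module. Choose a finite dimensional $H$-stable subspace generating $\mathcal N$ over $D$, and let $N$ be the $\rho(\mathbf U)$-submodule which it generates.

Then $N$ is killed by an ideal in $\mathcal J$ and has an $\mathfrak h$-stable good filtration. This gives the second inclusion in (a). Since $\mathcal N$ is a quotient of $D\otimes_{\mathbf U}N$, we have $SS(\pi^*F)\subset G\times\mathrm{AV}(N)$ in the left invariant trivialization of $T^*G$. As $\pi$ is smooth, taking the fibre at $1$ gives the first inclusion.

## 2. A lower bound for a singular support

**2.1.** In this section $\mathcal O$ is any nilpotent orbit. We prove:

(a) *$\mathcal O\cap\mathfrak h^\perp\subset SS(F)\cap T_o^*X$.*

We first deduce Theorem 0.3. Part (a) of the theorem follows from (a) and 1.5(a). By Gabber's theorem [Ga], the ideal of $\mathrm{AV}(N)$ is closed under the Poisson bracket. Since $\mathcal O$ is open in $\overline{\mathcal O}\supset\mathrm{AV}(N)$, part (b) follows. For spherical $H$ the variety $\mathcal O\cap\mathfrak h^\perp$ is known to be isotropic (see [LW, Theorem 3.8]), so (c) follows from (b).

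**2.2.** Let $\tilde H\subset\tilde G$ and $\tilde{\mathfrak h}\subset\tilde{\mathfrak g}$ be the inverse images of $H$ and $\mathfrak h$. Choose a ball $\Omega\subset\mathfrak g$ centred at $0$, so small that $\exp$ is an open embedding on $\Omega$ and that for $y\in\Omega$, $B\in\mathcal B$ we have
$$\exp y\in H\iff y\in\mathfrak h,\qquad \exp y\in B\iff y\in\mathfrak b.$$
The second condition can be met uniformly in $B$, because $\mathrm{ad}\,y$ is a power series in $\mathrm{Ad}(\exp y)-1$ for small $y$. Then $\exp^*K=K'$ on $\Omega$, compatibly with the actions of $W$.

Since $K'$ is equivariant for dilations, for any closed cone $C\subset\mathfrak g$ and any ball $\Omega'$ centred at $0$ we have

(a) $H^j_C(\mathfrak g,K')\xrightarrow{\ \sim\ }H^j_{C\cap\Omega'}(\Omega',K')$.

Restriction to $\exp\Omega$ therefore defines a $W$-equivariant map
$$\mathrm{res}:H^j_H(G,K)\to H^j_{\mathfrak h}(\mathfrak g,K').$$
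Its source and target are the Borel–Moore homology groups of $\tilde H$ and $\tilde{\mathfrak h}$ in degree $2\dim G-j$.

For a variety $Y$, the weights of $H^{BM}_k(Y)$ are at least $-k$. We say that a class is *of lowest weight* if it lies in the part of weight $-k$. We use the following facts from [De]. Fundamental classes are of lowest weight. This property is preserved by proper direct images, and by cap product with classes coming from a smooth projective variety. The localization sequence stays exact on the parts of lowest weight. On a smooth variety, the classes of lowest weight are those which come from a smooth compactification.

(b) *The image of $\mathrm{res}$ contains every class of lowest weight.*

For $Y\subset\mathcal B$ let $\tilde H_Y,\tilde{\mathfrak h}_Y$ be the parts of $\tilde H,\tilde{\mathfrak h}$ lying over $Y$. Let $Y$ be closed and let $a\in H^{BM}_*(\tilde{\mathfrak h}_Y)$ be of lowest weight. We show by noetherian induction on $Y$ that the direct image of $a$ in $H^{BM}_*(\tilde{\mathfrak h})$ lies in the image of $\mathrm{res}$.

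Choose a smooth irreducible nonempty open subset $Y^\circ\subset Y$ on which $\dim(\mathfrak h\cap\mathfrak b)$ is constant. Then $\tilde{\mathfrak h}_{Y^\circ}$ is a vector bundle over $Y^\circ$. Choose a smooth projective compactification $\bar Y$ of $Y^\circ$ with a morphism $\sigma:\bar Y\to Y$ extending the inclusion. Let $Z_{\mathfrak h}$ be the closure of $\tilde{\mathfrak h}_{Y^\circ}$ in $\mathfrak h\times\bar Y$.

By the choice of $\Omega$, the part of $\tilde H_{Y^\circ}$ over $\exp\Omega$ is identified with the part of $\tilde{\mathfrak h}_{Y^\circ}$ over $\Omega$. It is thus a connected manifold, and exactly one irreducible component of $\tilde H_{Y^\circ}$ meets it. Let $Z_H$ be the closure of that component in $H\times\bar Y$. Zariski and analytic closures agree, so $\exp$ identifies the part of $Z_{\mathfrak h}$ over $\Omega$ with the part of $Z_H$ over $\exp\Omega$. Hence for $\eta\in H^*(\bar Y)$ we have
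$$\mathrm{res}\big(\sigma_*(\eta\cap[Z_H])\big)=\sigma_*(\eta\cap[Z_{\mathfrak h}]).$$

By the Thom isomorphism and the facts above, we can choose $\eta$ so that $a-\sigma_*(\eta\cap[Z_{\mathfrak h}])$ vanishes over $Y^\circ$. This difference is of lowest weight, so it comes from a class of lowest weight on $\tilde{\mathfrak h}_{Y-Y^\circ}$. The induction hypothesis applies to that class, and (b) is proved.

**2.3.** Let $\Pi$ denote the locus of pairs $(x,y)$ with $\mathrm{Re}\langle x,y\rangle\ge0$, as well as its inverse images. We have $\hat K'=pr_{1*}\Gamma_\Pi\,pr_2^*K'$ by [KS, 3.7]. For an open subset $U\subset\mathfrak h^\perp$ in the analytic topology, put
$$\mathcal H^j(U)=H^j_\Pi(U\times\mathfrak g,\,pr_2^*K')=H^j_\Pi(U\times\tilde{\mathfrak g}).$$
Let $\Lambda=\{(x,B)\in\mathfrak h^\perp\times\mathcal B;\ x\perp\mathfrak b\}$, and let $\Lambda_U$ be its part over $U$.

The locus $\Pi\subset U\times\tilde{\mathfrak g}$ contains $U\times\tilde{\mathfrak h}$. It also contains $\{(x,y,B);\ x\perp\mathfrak b\}$, which is a vector bundle over $\Lambda_U$. Enlarging supports gives two maps
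$$\alpha_U:H^*_{\mathfrak h}(\mathfrak g,K')\to\mathcal H^*(U),\qquad \beta_U:H^{BM}_*(\Lambda_U)\to\mathcal H^*(U).$$
They are compatible with shrinking $U$, and $\alpha_U$ is $W$-equivariant.

(a) *Each $\beta_U$ is bijective. For $U=\mathfrak h^\perp$ the map $\alpha_U$ is bijective, and $\alpha_U^{-1}\beta_U$ preserves classes of lowest weight.*

Let $f$ be a fibrewise linear function on a complex vector bundle over a space $S$. Let $S'\subset S$ be the open set over which $f$ is not identically zero. The inclusions of $\{f=-1\}$ in $\{\mathrm{Re}f<0\}$, and of the latter in the part of the bundle over $S'$, are homotopy equivalences. Indeed all three are fibre bundles over $S'$ with contractible fibres.

Apply this to $f=\langle x,y\rangle$. The bundle $U\times\tilde{\mathfrak g}\to U\times\mathcal B$ gives the assertion on $\beta_U$. The bundle $\mathfrak h^\perp\times\tilde{\mathfrak g}\to\tilde{\mathfrak g}$ gives the assertion on $\alpha_U$. We also see that $\mathcal H^j(\mathfrak h^\perp)$ is the cohomology of the algebraic pair $(\mathfrak h^\perp\times\tilde{\mathfrak g},\{f=-1\})$, and that both maps come from inclusions of algebraic pairs. They are therefore isomorphisms of mixed Hodge structures, once their sources are viewed as cohomology with supports. In both cases the classes of lowest weight correspond to the part of weight $j$ of $\mathcal H^j(\mathfrak h^\perp)$. This proves (a).

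Let $i:\mathfrak h^\perp\to\mathfrak g$ be the inclusion. By base change we have, up to a renumbering of degrees,
$$\mathcal H^*(U)=H^*(U,i^!\hat K'),\qquad H^{BM}_*(\Lambda_U)=H^*(U,i^!\mathbf S).$$
The map $\beta_U$ is induced by the isomorphism in 1.1(a), which is the sheaf version of $\beta$ for $\mathfrak h=0$. We let $W$ act on $\mathbf S$ through this isomorphism, so that $\beta_U$ is $W$-equivariant.

**2.4.** Let $Z$ be an irreducible component of $\mathcal O\cap\mathfrak h^\perp$. Let $x$ be a smooth point of $Z$ lying on no other component. We show:

(a) *There is an $E$-isotypic class $c\in H^*_H(G,K)$ such that $\alpha_U(\mathrm{res}\,c)\ne0$ for every neighbourhood $U$ of $x$ in $\mathfrak h^\perp$.*

The variety $\Lambda_Z$ is a locally trivial fibration over $Z$ whose fibre $\mathcal B_x$ is equidimensional [Sp, II.1]. Let $b\in H^{BM}_*(\Lambda)$ be the fundamental class of its closure. By 2.3(a) and 2.2(b) there is a class $c'$ with $\alpha_{\mathfrak h^\perp}(\mathrm{res}\,c')=\beta_{\mathfrak h^\perp}(b)$. Let $c$ be the $E$-isotypic component of $c'$. We must show that the restriction of $b$ to $\Lambda_U$ has a nonzero $E$-isotypic component.

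Shrinking $U$, we may assume that $U\cap\overline{\mathcal O}=U\cap Z$ is a connected manifold over which $\Lambda_Z$ is trivial. The top Borel–Moore homology of $\Lambda_{U\cap Z}$ is then the top homology of $\mathcal B_x$. The fundamental class corresponds to $[\mathcal B_x]$, which is nonzero and invariant under the centralizer of $x$. By 1.1(a) it is $E$-isotypic.

Also by 1.1(a), the $E$-isotypic part of $i^!\mathbf S$ on $U$ is supported on $U\cap Z$. Hence $H^{BM}_*(\Lambda_{U\cap Z})\to H^{BM}_*(\Lambda_U)$ is bijective on $E$-isotypic parts. This map sends the fundamental class to the restriction of $b$, so (a) follows.

**2.5.** Suppose that the point $x$ of 2.4 is not in $SS(F)$. Fix a norm on $T_oX=\mathfrak g/\mathfrak h$. Fix a holomorphic chart of $X$ at $o$, with values in $T_oX$, whose differential at $o$ is the identity. For $\epsilon>0$ put
$$C_\epsilon=\{v\in T_oX;\ \mathrm{Re}\langle x,v\rangle\ge\epsilon|v|\},$$
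and let $\tilde C_\epsilon$ be the inverse image of $C_\epsilon$ in $\mathfrak g$.

The limit of the stalks $H^j_{C_\epsilon}(F)_o$ as $\epsilon\to0$ is the $j$-th cohomology of the stalk at $x$ of the microlocalization of $F$ at $o$ [KS, 4.3.2]. It is zero since $x\notin SS(F)$ [KS, 5.4.10]. The class $c$ of 2.4(a) lies in
$$E\otimes H^*_H(G,K_E)=E\otimes H^*_{\{o\}}(X,F).$$
So for some $\epsilon$ and some neighbourhood $X'$ of $o$, the image of $c$ in the cohomology of $K$ on $\pi^{-1}(X')$ with supports in $\pi^{-1}(C_\epsilon\cap X')$ is zero.

Write $\bar y$ for the image of $y\in\mathfrak g$ in $\mathfrak g/\mathfrak h$. The function $\pi(\exp y)-\bar y$ vanishes on $\mathfrak h$ and has zero differential at $0$, so it is $O(|y|\,|\bar y|)$. Hence for small $y$, the condition $\pi(\exp y)\in C_\epsilon$ implies $y\in\tilde C_{\epsilon/2}$. By 2.2(a), the image of $\mathrm{res}\,c$ in $H^*_{\tilde C_{\epsilon/2}}(\mathfrak g,K')$ is therefore zero.

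Let $U\subset\mathfrak h^\perp$ be the ball of radius $\epsilon/2$ around $x$ for the dual norm. Then $U\times\tilde C_{\epsilon/2}\subset\Pi$, so $\alpha_U$ factors through $H^*_{\tilde C_{\epsilon/2}}(\mathfrak g,K')$. Thus $\alpha_U(\mathrm{res}\,c)=0$, contradicting 2.4(a).

We conclude that $x\in SS(F)$. Such points $x$ are dense in $Z$ and $SS(F)$ is closed, so 2.1(a) holds. Theorem 0.3 is proved.

## 3. Full intersections

**3.1.** Let $\mathcal O,\mathcal O_M$ be special. Write $p\mapsto\bar p$ for the projection $P\to M$ and for its differential. Apply 0.3(b) to the group $G\times M$, the special orbit $\mathcal O\times\mathcal O_M$ and the subgroup $H=\{(p,\bar p);\ p\in P\}$. We have $\mathfrak h^\perp=\{(y,-\bar y);\ y\in\mathrm{Lie}\,P\}$ and $-\mathcal O_M=\mathcal O_M$, so
$$(\mathcal O\times\mathcal O_M)\cap\mathfrak h^\perp\cong\mathcal O\cap(\mathcal O_M+\mathfrak u).$$
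Hence this intersection is full. Since the zero orbit is special, this proves the "only if" parts of 0.2(a) and 0.2(b).

By the restriction formula for Springer representations [L2, 8.3], the multiplicity in 0.4(b) is the number of irreducible components of $\mathcal O\cap(\mathcal O_M+\mathfrak u)$ of dimension $\frac12(\dim\mathcal O+\dim\mathcal O_M)$. This proves 0.4(b).

**3.2.** Now let $\mathcal O,\mathcal O_M$ be arbitrary. We say that $(P,\mathcal O_M)$ *detects* $\mathcal O$ if $\mathcal O\cap(\mathcal O_M+\mathfrak u)$ is not full. This forces $P\ne G$. Let $\mathcal O'$ be the orbit induced from $\mathcal O_M$, and consider the natural map
$$\mu:\mathcal X=G\times^P(\mathcal O_M+\mathfrak u)\to\overline{\mathcal O'}.$$
The variety $\mathcal X$ is smooth and symplectic of dimension $\dim\mathcal O'$, and over $\mathcal O'$ the map $\mu$ is a connected finite covering. Comparing the fibrations of $\mu^{-1}(\mathcal O)$ over $G/P$ and over $\mathcal O$, we obtain:

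(a) *$(P,\mathcal O_M)$ detects $\mathcal O$ if and only if, for $e\in\mathcal O$, the fibre $\mu^{-1}(e)$ has an irreducible component of dimension less than $\frac12(\dim\mathcal O'-\dim\mathcal O)$.*

With 3.1 this gives 0.4(a). To finish the proof of 0.2 it is enough to show:

(b) *If $G$ is almost simple and $\mathcal O$ is not special, then $\mathcal O$ is detected by a pair $(P,\mathcal O_M)$ with $\mathcal O_M$ special. Except for the orbit $A_7$ in type $E_8$, one can take $\mathcal O_M=0$.*

Indeed, the question depends only on the derived algebra of $\mathfrak g$. Moreover, a pair which detects one simple factor of an orbit gives a pair which detects the orbit: in the other factors take a Borel subgroup and the zero orbit. In type $A$ all orbits are special, so there is nothing to prove. The next two subsections give the tools for the other types.

**3.3.** Let $P_1$ be a parabolic subgroup with Levi subgroup $G_1$ and unipotent radical $U_1$. Let $\mathcal O_1$ be an orbit of $G_1$ contained in $\mathcal O$. Let $Q$ be a parabolic subgroup of $G_1$ with Levi subgroup $M$.

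(a) *If $(Q,\mathcal O_M)$ detects $\mathcal O_1$ in $G_1$, then $(QU_1,\mathcal O_M)$ detects $\mathcal O$ in $G$.*

Let $\mathfrak g_1=\mathrm{Lie}\,G_1$. The projection $q:\mathcal O\cap\mathrm{Lie}\,P_1\to\mathfrak g_1$ takes values in $\overline{\mathcal O}\cap\mathfrak g_1$, since $q(y)$ is a limit of conjugates of $y$. The orbit $\mathcal O_1$ is open in $\overline{\mathcal O}\cap\mathfrak g_1$, since $[\mathfrak g,e]\cap\mathfrak g_1=[\mathfrak g_1,e]$ for $e\in\mathcal O_1$.

By assumption, the intersection attached to $(Q,\mathcal O_M)$ and $\mathcal O_1$ has a nonempty open subset $Z$ of dimension less than $\frac12(\dim\mathcal O_1+\dim\mathcal O_M)$. Then $q^{-1}(Z)$ is open in the intersection attached to $(QU_1,\mathcal O_M)$ and $\mathcal O$, and it contains $Z$. By 0.1(a) its dimension is less than $\frac12(\dim\mathcal O+\dim\mathcal O_M)$. This proves (a).

**3.4.** We keep the notation of 3.2. For $n\ge2$ let $R$ be the sum of two copies of the reflection representation of $S_n$. Let $S$ be a Slodowy slice at a nilpotent element $e_0$, and let $\Sigma$ be an irreducible component of $S\cap\overline{\mathcal O'}$. Assume the following.

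(i) $e_0$ is not conjugate to an element of $(\overline{\mathcal O}_M-\mathcal O_M)+\mathfrak u$. (This is automatic when $\mathcal O_M=0$.)

(ii) There is an isomorphism $\Sigma\cong R/S_n$ such that, for $v\in R$ with image $e\in\Sigma$, the fixed space of the stabilizer of $v$ has codimension $\dim\mathcal O'-\dim Ge$ in $R$.

(iii) The covering $\mu$ is nontrivial over $\Sigma\cap\mathcal O'$.

We show:

(a) *$(P,\mathcal O_M)$ detects every orbit $\mathcal O\ne\mathcal O'$ which meets $\Sigma$.*

The affine space $S$ is transversal to the $G$-orbits. So $\mu^{-1}(S)$ is smooth with trivial canonical bundle, and $\mu^{-1}(S\cap\mathcal O')$ is dense in it. Every nilpotent orbit meeting $S$ has $e_0$ in its closure. So by (i), the map $\mu^{-1}(S)\to S$ is projective.

By (ii), $\Sigma\cap\mathcal O'=R^\circ/S_n$, where $R^\circ$ is the locus of free action. This locus is simply connected. By (iii), some connected component $\tilde\Sigma$ of $\mu^{-1}(S)$ restricts over $\mathcal O'$ to $R^\circ/\Gamma$, for a proper subgroup $\Gamma\subset S_n$. Stein factorization gives a resolution $\tau:\tilde\Sigma\to R/\Gamma$. It is crepant, because $\tilde\Sigma$ has trivial canonical bundle. Hence the standard symplectic form of $R$ defines a symplectic form on $\tilde\Sigma$ [Be].

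By [Ve], the existence of such a resolution implies that $\Gamma$ is generated by symplectic reflections, that is, by transpositions. So $\Gamma$ is a Young subgroup. By [Ka, 2.11], $\tau$ is semismall. Hamiltonian vector fields on $R/\Gamma$ lift to $\tilde\Sigma$, and they span the tangent spaces of the strata defined by stabilizers. So the fibre dimension of $\tau$ is locally constant on each stratum. It follows that for every $v\in R$, with stabilizer $\Gamma_v$ in $\Gamma$,

(b) $\dim\tau^{-1}(\Gamma v)\le\frac12\,\mathrm{codim}\,R^{\Gamma_v}$.

Now let $e\in\mathcal O\cap\Sigma$ and let $v\in R$ lie over $e$. The stabilizer $\Gamma'$ of $v$ in $S_n$ is a nontrivial Young subgroup. Some transposition is not in $\Gamma$, and all transpositions are conjugate. After replacing $v$ by a point of its $S_n$-orbit we may thus assume that $\Gamma'\not\subset\Gamma$. Then $\Gamma_v=\Gamma\cap\Gamma'$ is a Young subgroup strictly contained in $\Gamma'$, so it has a strictly larger fixed space. By (b) and (ii),
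$$\dim\tau^{-1}(\Gamma v)<\tfrac12(\dim\mathcal O'-\dim\mathcal O).$$
As $\tau^{-1}(\Gamma v)$ is a nonempty open and closed subset of $\mu^{-1}(e)$, assertion (a) follows from 3.2(a).

## 4. Type $B,C,D$

**4.1.** Let $G$ be $Sp(V)$ or $SO(V)$. We call an integer *free* if it is even in the symplectic case, or odd in the orthogonal case. Thus the parts of a Jordan partition which are not free have even multiplicity. By [CM, 6.3], an orbit is non-special if and only if its partition has a non-free part $b$ such that the number $r$ of free parts larger than $b$ satisfies
$$r\equiv\dim V+1\pmod 2 .$$

Let $\mathcal O$ be such an orbit and let $e\in\mathcal O$. A pair of equal parts $a,a$ can be split off into a factor $GL_a$ of a Levi subgroup, and this changes the parity of neither $r$ nor $\dim V$. By 3.3 and the remark on simple factors in 3.2, we may assume that the partition of $e$ consists of $b,b$ and of distinct free parts.

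We can then write $V=V_0\oplus(V_1\otimes\mathbb C^2)$, where $\dim V_1=b$ and $e$ acts on the second summand through a single Jordan block on $V_1$. The group $SL_2$ acting on $\mathbb C^2$ is a subgroup of $G$ which centralizes an $\mathfrak{sl}_2$-triple containing $e$. Put
$$\Sigma=\{e+y;\ y\in\mathfrak{sl}_2\text{ nilpotent}\}\cong\mathbb C^2/\{\pm1\}.$$

Let $e'\in\Sigma-\{e\}$ and let $\mathcal O'$ be its orbit. The partition $c_1\ge\dots\ge c_N>0$ of $e'$ is obtained from that of $e$ by replacing $b,b$ with $b+1,b-1$. The formula for dimensions of centralizers gives $\dim\mathcal O'=\dim\mathcal O+2$. Hence $\Sigma$ is a component of the intersection of $\overline{\mathcal O'}$ with a Slodowy slice at $e$, and 3.4(ii) holds with $n=2$.

Let $z=-1\in SL_2$; it centralizes $e'$. We shall prove:

(a) *There is a parabolic subgroup $P$ with Richardson orbit $\mathcal O'$ such that $e'\in\mathfrak u$ and $z\notin P$.*

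Assume this and take $\mathcal O_M=0$. A path from $1$ to $z$ in $SL_2$ moves $e'$ along a loop in $\Sigma-\{e\}$. The monodromy of this loop on $\mu^{-1}(e')$ is the action of $z$, which is nontrivial by (a). So 3.4(iii) holds, and $(P,0)$ detects $\mathcal O$.

**4.2.** For a Jordan partition $c_*$, extended by zeros, put $g_k=c_k-c_{k+1}$. Consider the following two operations at a position $k$.

(I) If $g_k\ge2$, subtract $2$ from $c_1,\dots,c_k$.

(II) If $c_k=c_{k+1}$ is free, $g_{k+1}>0$, and either $k=1$ or $g_{k-1}>0$, subtract $2$ from $c_1,\dots,c_{k-1}$ and $1$ from $c_k,c_{k+1}$.

In both cases we get a Jordan partition $c'_*$ for the group $G'$ of the same kind in dimension $\dim V-2k$. By the rule for induction [CM, 7.3], the orbit induced from $0\times c'_*$ on $GL_k\times G'$ has partition $c_*$.

Now let $c_*$ be the partition of $e'$. All its parts are free. We have $c_{r+1}=b+1$ and $c_{r+2}=b-1$, and for $j\le N$ the gap $g_j$ can vanish only if $j=r$ or $j=r+2$. Put
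$$\mathcal K=\{k\in[1,N-1];\ k\equiv r\bmod 2\}.$$
For each $k\in\mathcal K$, in any order, apply (I) at $k$ until $g_k=0$ and then apply (II) at $k$.

We check that this is possible. Operation (I) changes only $g_k$, and (II) only lowers $g_{k-1}$ and $g_{k+1}$ by $1$. The operations at other elements of $\mathcal K$ do not change the parity of $c_k$ or $c_{k+1}$. A gap $g_j$ with $j\not\equiv r$ and $j<N$ is initially at least $2$ and is lowered at most twice. The gap $g_N$ is initially positive and is lowered at most once.

In the resulting sequence all odd terms precede all even terms, zeros included. Indeed, in type $C$ the odd terms are those in positions $k,k+1$ with $k\in\mathcal K$; in type $B$ only the first term is odd; in type $D$ no term is odd. So at most one gap is odd, and further operations (I) lead to the partition of a zero orbit. By transitivity of induction:

(a) *every partition met in this process is the partition of a Richardson orbit.*

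For a very even partition this applies to both orbits, since they are conjugate under the full orthogonal group.

**4.3.** We prove 4.1(a). Write $V$ as an orthogonal sum of Jordan blocks $J_1,\dots,J_N$ of $e'$, with $\dim J_j=c_j$, so that $z$ acts by $-1$ on $J_{r+1}\oplus J_{r+2}$ and by $1$ on the other blocks. (If $b=1$ then $J_{r+2}=0$.) Put $k=r$ if $r>0$. If $r=0$, then $G$ is of type $B$ and $N\ge3$, and we put $k=2$. In both cases $k\in\mathcal K$, and $z$ acts on $J_k,J_{k+1}$ with opposite signs. We carry out the operations at this $k$ first.

Operation (I) is realized by the isotropic subspace $V'=\bigoplus_{j\le k}\ker(e'|J_j)$. It is killed by $e'$ and stable under $z$. The space $V'^\perp/V'$ is again an orthogonal sum of Jordan blocks, on which $z$ acts with the same signs. We repeat this until $c_k=c_{k+1}$.

We can then identify $J_k$ with $J_{k+1}$ by an isometry commuting with $e'$. The subspaces $J^\pm=\{(v,\pm\sqrt{-1}\,v)\}$ of $J_k\oplus J_{k+1}$ are isotropic and $e'$-stable, and $z$ interchanges them. Operation (II) is realized by
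$$V'=\ker(e'|J^+)\oplus\bigoplus_{j<k}\ker(e'|J_j),$$
which is not stable under $z$.

By 4.2(a), the element induced by $e'$ on this last space $V'^\perp/V'$ is a Richardson element for the stabilizer of some isotropic flag. Lift this flag and the successive subspaces $V'$ to $V$. We obtain an isotropic flag which is not stable under $z$. By transitivity of induction, its stabilizer $P$ satisfies 4.1(a). This proves 3.2(b) in types $B,C,D$.

## 5. Exceptional groups

**5.1.** Let $G$ be adjoint of exceptional type. We name orbits by their Bala–Carter labels, as in [CM, 8.4]. The numbers of non-special orbits in types $G_2,F_4,E_6,E_7,E_8$ are $2,5,4,10,24$. Each of them occurs in 5.2 or in 5.3.

**5.2.** Each line of the table below gives an even special orbit $\mathcal O'$ and the non-special orbits in its special piece, the smallest one last. It also gives the integer $n$ such that Lusztig's canonical quotient $\bar A(\mathcal O')$ is $S_n$, the Levi subgroup $M_0$ defined by the zeros of the weighted Dynkin diagram of $\mathcal O'$, and a second Levi subgroup $M$.

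| $G$ | $\mathcal O'$ | non-special orbits | $n$ | $M_0$ | $M$ |
|---|---|---|---|---|---|
| $G_2$ | $G_2(a_1)$ | $\tilde A_1,\ A_1$ | 3 | $\tilde A_1$ | $A_1$ |
| $F_4$ | $F_4(a_3)$ | $C_3(a_1),\ B_2,\ \tilde A_2+A_1,\ A_2+\tilde A_1$ | 4 | $\tilde A_2+A_1$ | $B_2$ |
| $E_6$ | $E_6(a_3)$ | $A_5$ | 2 | $3A_1$ | $A_2$ |
| $E_6$ | $D_4(a_1)$ | $A_3+A_1,\ 2A_2+A_1$ | 3 | $2A_2+A_1$ | $A_3+A_1$ |
| $E_7$ | $E_7(a_3)$ | $D_6$ | 2 | $(3A_1)'$ | $A_2$ |
| $E_7$ | $E_7(a_5)$ | $D_6(a_2),\ A_5+A_1$ | 3 | $2A_2+A_1$ | $(A_3+A_1)'$ |
| $E_8$ | $E_8(a_3)$ | $E_7$ | 2 | $3A_1$ | $A_2$ |
| $E_8$ | $E_8(a_5)$ | $D_7$ | 2 | $A_2+3A_1$ | $2A_2$ |
| $E_8$ | $E_8(b_5)$ | $E_7(a_2),\ E_6+A_1$ | 3 | $2A_2+A_1$ | $A_3+A_1$ |
| $E_8$ | $E_8(a_7)$ | $E_7(a_5),\ E_6(a_3)+A_1,\ D_6(a_2),$ $D_5(a_1)+A_2,\ A_5+A_1,\ A_4+A_3$ | 5 | $A_4+A_3$ | $A_5+A_1$ |
| $E_8$ | $E_8(b_6)$ | $A_7$ | 2 | $A_3+A_2+A_1$ | $D_4+A_2$ |

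In the last line let $\mathcal O_M$ be the minimal orbit of the factor $D_4$, which is special and rigid. In the other lines let $\mathcal O_M=0$. By the tables of induced orbits ([Sp], [GE]), $\mathcal O'$ is induced from $\mathcal O_M$. Let $e_0$ lie in the last orbit of the line, and let $\Sigma$ be the intersection of $\overline{\mathcal O'}$ with a Slodowy slice at $e_0$. We check the assumptions of 3.4.

Condition (i) needs checking only in the last line. There $\overline{\mathcal O}_M-\mathcal O_M=\{0\}$, and $\dim G\mathfrak u=210$ is less than $\dim Ge_0=218$.

By the main theorem of [FJLS], $\Sigma\cong R^k/S_n$ for some $k$, and two points of $R^k$ have images in the same nilpotent orbit exactly when their stabilizers are conjugate. In every line $\dim\Sigma=2(n-1)$, so $k=1$. This gives (ii).

Since $\mathcal O'$ is even, it is birationally induced from the zero orbit of $M_0$. By [Lo, Theorem 4.4], a pair consisting of a Levi subgroup and a birationally rigid orbit from which $\mathcal O'$ is birationally induced is unique up to conjugacy. The orbit $\mathcal O_M$ is rigid and $M$ is not conjugate to $M_0$, so $\mu$ has degree greater than $1$. The component group $A(\mathcal O')$ of the centralizer thus acts nontrivially on a general fibre of $\mu$.

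By [JLSY, 1.2, 1.3], the natural map $\pi_1(\Sigma\cap\mathcal O')\to\bar A(\mathcal O')$ is bijective. Moreover $A(\mathcal O')=\bar A(\mathcal O')$, except in the last line, where these groups are $S_3$ and $S_2$. In all cases the image of $\pi_1(\Sigma\cap\mathcal O')$ lies in no proper normal subgroup of $A(\mathcal O')$. It therefore acts nontrivially on the fibre, which gives (iii).

By 3.4(a), every non-special orbit in the table is detected by $(P,\mathcal O_M)$, where $P$ is any parabolic subgroup with Levi subgroup $M$.

**5.3.** Each remaining non-special orbit contains a non-special orbit of a proper Levi subgroup. In the lines below, the Levi subgroup is written before the colon and the orbits after it.

*Type $F_4$.*

- $B_2$: $A_1$.

*Type $E_6$.*

- $D_4$: $3A_1$.

*Type $E_7$.*

- $E_6$: $(3A_1)'$, $2A_2+A_1$, $(A_3+A_1)'$, $(A_5)'$.
- $D_4+A_1$: $4A_1$.
- $D_5+A_1$: $A_3+2A_1$.
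- $D_6$: $D_4+A_1$.

*Type $E_8$.*

- $E_7$: $3A_1$, $4A_1$, $2A_2+A_1$, $A_3+A_1$, $A_3+2A_1$, $D_4+A_1$, $A_5$, $D_6$.
- $E_6+A_1$: $2A_2+2A_1$.
- $D_4+A_2$: $A_2+3A_1$.
- $D_5+A_2$: $A_3+A_2+A_1$.
- $D_7$: $2A_3$, $D_5+A_1$.

The non-special orbits of the classical factors used here are $(2,2,1)$ in $B_2$, $(3,2,2,1)$ in $D_4$, $(5,2,2,1)$ in $D_5$, $(7,2,2,1)$ in $D_6$, and $(5,4,4,1)$, $(9,2,2,1)$ in $D_7$.

By Section 4, 5.2, 3.3 and induction on the rank, each of these orbits is detected by a pair $(P,0)$. This completes the proof of 3.2(b) and of Theorem 0.2.

## 6. Relation with the maps $\Phi,\Psi$

**6.1.** Recall that $\Phi$ maps the conjugacy classes of $W$ onto the unipotent classes [L4], and that $\Psi(\mathcal O)$ is the class in $\Phi^{-1}(\mathcal O)$ with the smallest fixed space [L5]. By Theorem 0.2, the set of classes $\Psi(\mathcal O)$ with $\mathcal O$ special has a definition free of representation theory. In simply laced types the two constructions are related as follows.

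(a) *Let $G$ be simply laced. If $\mathcal O\cap\mathfrak u$ is not full for some $P$, then $\Phi^{-1}(\mathcal O)$ contains a class other than $\Psi(\mathcal O)$. In type $E_6$ the converse holds.*

By 0.2 such an orbit is non-special, and we may assume that $G$ is almost simple. In type $D$, let $b$ be as in 4.1, and let $(r_*,p_*)$ be the pair representing $\Psi(\mathcal O)$ in [L5, 1.2]. The part $b$ falls under case (v) there, so it occurs in $r_*$. Moving two entries $b$ from $r_*$ to $p_*$ gives a second element of the fibre.

In type $E$, the tables in [L5, 2.4–2.6] show that the fibre of $\Phi$ over each non-special orbit has more than one element. In type $E_6$ there are only four such fibres, namely those over $3A_1$, $2A_2+A_1$, $A_3+A_1$ and $A_5$. The converse in that type therefore follows from 0.2(b).
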